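\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\open}{\mathrm{open}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\U}{{\cup}}

\begin{document}
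\title{Homological mirror symmetry for\\ local Calabi--Yau manifolds of type $\widetilde{A}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the split-closed derived Fukaya--Seidel category of a local Calabi--Yau manifold of type $\widetilde{A}$ is equivalent to the derived category of the zero locus of its open Gromov--Witten potential in the mirror abelian variety.
This holds in every dimension, for every polarization type and for every invariant toric K\"ahler class.
The main step is a generation theorem, which also holds for all Kulikov degenerations of Calabi--Yau manifolds.
\end{abstract}

\section{Introduction}

This article proves homological mirror symmetry for the local Calabi--Yau manifolds of type $\widetilde{A}$.
Kanazawa--Lau \cite{KL} built the SYZ mirrors of these manifolds by counting holomorphic discs.
They found that the counts assemble into a theta function $F^\open$, in agreement with a prediction of Hollowood--Iqbal--Vafa \cite{HIV}.
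We have three main results.
The first identifies the whole Fukaya--Seidel category with the derived category of the hypersurface $\{F^\open=0\}$.
The second is a generation theorem for Fukaya--Seidel categories of Calabi--Yau degenerations.
The third passes from mirror symmetry for the fiber of a degeneration to mirror symmetry for its total space.

We work over the Novikov field $\Lambda$, without a $B$-field.
The objects of the Fukaya--Seidel category $\cF(X)$ are embedded, graded, spin Lagrangians which are tautologically unobstructed and are fibered near infinity (Definition \ref{def:brane}).
They need not be fibered anywhere else.
We write $D^\pi$ for the split-closed pretriangulated envelope, and all equivalences are $A_\infty$ equivalences.

\subsection*{Main target geometries}

For ${\bf d}=(d_1,\ldots,d_g)$, the manifold $X_{({\bf d})}$ is a crepant resolution of the fiber product over the disc $\D$ of $g$ elliptic surfaces with singular fibers $I_{d_1},\ldots,I_{d_g}$.
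It is the quotient of an open subset of a toric Calabi--Yau manifold of infinite type by the lattice $\Gamma=d_1\Z\times\cdots\times d_g\Z$.
We allow any $\Gamma\subset\Z^g$ of finite index and any $\Gamma$-periodic unimodular triangulation which carries an invariant K\"ahler class, and we say that the resulting manifold $X$ is of type $\widetilde A$ (Section \ref{sec:toric}).
The K\"ahler class is given by a convex function $\varphi:\Z^g\to\R$ with quadratic part $\frac12\langle v,Bv\rangle$.
The open Gromov--Witten potential is
\begin{equation}\label{eq:Fopen}
F^\open(z)=\sum_{v\in\Z^g}\Delta_v\,q^{\varphi(v)}z^v,\qquad
\Delta_v=\sum_{C}n_{\beta_v+C}\,q^{\omega(C)},
\end{equation}
where $n_{\beta_v+C}$ counts stable discs in the basic class $\beta_v$ with spheres of total class $C$ attached.
It is a theta function on the abelian variety $A=(\Lambda^\times)^g/q^{B\Gamma}$.
The SYZ mirror of \cite{KL} is the conic fibration $uv=F^\open$ over $A$, and its discriminant is $H=\{F^\open=0\}$.

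\begin{Thm}[Theorem \ref{thm:main}]\label{thm:A}
Let $X\to\D$ be a local Calabi--Yau manifold of type $\widetilde A$, of any dimension $g+1\ge2$.
Then $H$ is smooth and
$$D^\pi\cF(X)\simeq D^b\mathrm{Coh}(H).$$
\end{Thm}

For $X_{(1,\ldots,1)}$ the hypersurface $H$ is a theta divisor.
For the 3-fold $X_{(d_1,d_2)}$ it is a curve of genus $d_1d_2+1$.

\subsection*{Degenerations of Calabi--Yau manifolds}

Let $M$ be the smooth fiber of a degeneration.
Transporting a Lagrangian $\ell\subset M$ along a U-shaped arc around the critical value gives a Lagrangian $\U\ell$ in the total space.
The difficulty in Theorem \ref{thm:A} is to control Lagrangians which are not of this form.
There are no Lefschetz thimbles to decompose them into, because the critical locus has positive dimension when $g\geq 2$.
There are no Weinstein cocores either, because $X$ contains rational curves.

\begin{Thm}[Theorem \ref{thm:gen}, Propositions \ref{prop:Kulikov} and \ref{prop:toric}]\label{thm:B}
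Let $X$ be of type $\widetilde A$, or the Landau--Ginzburg model of a Kulikov degeneration of Calabi--Yau manifolds.
Then the Lagrangians $\U\ell$ split-generate $\cF(X)$.
\end{Thm}

The proof rotates a Lagrangian $K$ many times around the singular fiber.
Each turn changes $K$ only by U-shaped Lagrangians.
On the other hand, $N$ turns shift its grading by $2N$, up to an error which is bounded independently of $N$.
The morphism from the rotated Lagrangian back to $K$ therefore vanishes for degree reasons, and $K$ is a summand of its cone.

Kanazawa--Lau proposed that, for any mirror pair $(M,Y)$, the degeneration of $M$ at the large complex structure limit is mirror to an ample divisor in $Y$ \cite[Section 7]{KL}.
We prove the following form of this proposal.
The symplectic side is the degeneration, as it is in their SYZ construction.

\begin{Thm}[Theorem \ref{thm:fiber}]\label{thm:C}
Let $X$ be as in Theorem \ref{thm:B}, with monodromy $\mu$.
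Let $Y$ be a smooth connected projective variety with an ample line bundle $\cL$.
Suppose that an equivalence $D^\pi\cF(M)\simeq D^b\mathrm{Coh}(Y)$ sends $\mu^k\ell_0$ to $\cL^k$ for some brane $\ell_0$ and all $k\in\Z$.
Counting holomorphic sections defines $s\in H^0(Y,\cL)$.
If $s\neq0$, then $D^\pi\cF(X)\simeq\Perf(\{s=0\})$.
\end{Thm}

We verify these hypotheses for type $\widetilde A$, where $s$ turns out to be $F^\open$ up to a scalar.
We do not verify them for other degenerations.

\subsection*{Related works}

The Landau--Ginzburg mirror of a theta divisor was proposed by Seidel \cite{Sei-Spec} and by Abouzaid--Auroux--Katzarkov \cite{AAK}.
Cannizzo \cite{Can} proved mirror symmetry at the level of cohomology for a one-parameter family of genus $2$ curves.
Azam--Cannizzo--Lee--Liu \cite[Theorem 1.8]{ACLL} have extended this to generic theta divisors of every dimension.
Their theorem identifies the cohomological category of certain U-shaped Lagrangians with that of the line bundles restricted from a principally polarized abelian variety.
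It holds over $\C$ and allows a $B$-field, neither of which we treat.
What is new in Theorem \ref{thm:A} is generation, the $A_\infty$ equivalence, and the case of arbitrary polarizations.
In the last case the functions $\Delta_v$ are no longer a common factor, and they affect the hypersurface.

For hypersurfaces in $(\C^\times)^n$, Abouzaid--Auroux \cite{AA} constructed a fully faithful embedding.
In \cite[Remark 1.4]{AA} they observe that generation should follow from stop removal and the vanishing of a wrapped Fukaya category, and they leave this open in the non-exact case.
Theorem \ref{thm:B} follows that outline when the fibers are compact.

Several other ideas are borrowed.
Proposition \ref{prop:triangle} is a non-exact version of the wrapping triangle of Ganatra--Pardon--Shende \cite{GPS}, and its proof uses the open mapping theorem as Biran--Cornea do \cite{BC}.
The use of a growing shift of grading to obtain split-generation goes back to Seidel's work on the quartic surface \cite{Sei-Q}.
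Related index estimates near a normal crossing divisor appear in McLean's work \cite{McL2}.
Proposition \ref{prop:cup} is a form of the exact triangle for Orlov's functor, due to Seidel, Abouzaid--Ganatra and Sylvan; see \cite[Section 1.3]{AA} and \cite{Syl,Jef}.
The comparison between counts of sections and counts of discs is also central to \cite{AA,Can,ACLL}.
Mirror symmetry for the fiber torus rests on a theorem of Abouzaid \cite{Abo}.

\subsection*{Structure of Article}

Section \ref{sec:LG} introduces a positivity condition on Landau--Ginzburg models and proves it for Kulikov degenerations.
Section \ref{sec:gen} proves the generation theorem, and Section \ref{sec:fiber} proves Theorem \ref{thm:C}.
Section \ref{sec:A} applies both to type $\widetilde A$.
Section \ref{sec:spec} records what remains open, and the Appendix contains an algebraic lemma.

\section{Positive Landau--Ginzburg models}\label{sec:LG}

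\subsection{Growth of the phase}

\begin{Def}[Landau--Ginzburg model]
A Landau--Ginzburg model is a symplectic manifold $(X,\omega)$ of dimension $2n$ with a homotopy class of trivializations of its canonical bundle, a proper function $r:X\to\R$ which is bounded below, and an identification
\begin{equation}\label{eq:end}
\{r\ge0\}=\frac{[0,\infty)\times\R\times M}{(r,\alpha+1,x)\sim(r,\alpha,\mu(x))},\qquad \omega=dr\wedge d\alpha+\omega_M.
\end{equation}
The fiber $(M,\omega_M)$ is closed and connected, and the monodromy $\mu$ is a symplectomorphism of $M$.
\end{Def}

We write $\pi=(r,\alpha):\{r\geq 0\}\to[0,\infty)\times\R/\Z$.
Let $\rho^t$ be the Hamiltonian flow of $r$.
On \eqref{eq:end} it is $\alpha\mapsto\alpha+t$.

Choose a compatible almost complex structure and a complex volume form $\Omega$ in the given class.
The phase of a Lagrangian frame $e=(e_1,\ldots,e_n)$ is $\arg\Omega(e)$.
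Let $\psi_t(e)\in\R$ be the change of phase along the path $d\rho^{t'}(e)$, $0\le t'\le t$.

\begin{Def}[Positivity]
The model $X$ is positive if $\psi_t\to\infty$ as $t\to\infty$, uniformly on the Lagrangian frames over $\{r\le0\}$.
\end{Def}

A different choice of almost complex structure and of $\Omega$ changes $\psi_t$ by a bounded amount.
The flow commutes with translation in $r$ on \eqref{eq:end}.
Hence, for a positive model, the convergence is uniform over every compact set.

\begin{Lem}\label{lem:torus}
Suppose that every point of $\{r\le0\}$ has a connected neighborhood with a Hamiltonian torus action, with moment map $m$, on which $r=\phi\circ m$ for a smooth function $\phi$.
Let $\nu$ be the linear function on the Lie algebra which assigns to a circle subgroup the winding number of $\Omega$ along it.
If $\nu(d\phi)=1$ identically, then $\psi_t=2\pi t+O(1)$, and $X$ is positive.
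\end{Lem}

\begin{proof}
It is enough to work over a compact invariant subset of one such neighborhood.
For $\xi$ in the Lie algebra, let $\psi_\xi(e)$ be the change of phase along the action of $\exp(t\xi)$, $0\le t\le1$.
The function $\psi_\xi(e)-2\pi\nu(\xi)$ is continuous and is periodic in $\xi$, so it is bounded.

We have $\rho^t(x)=\exp\big(t\,d\phi(m(x))\big)\cdot x$.
Fix $x$ and put $\xi=d\phi(m(x))$.
Differentiating in $x$ gives
$$d\rho^t_x=d(\exp t\xi)_x\circ(1+tS),$$
where $S$ is an endomorphism of $T_xX$ independent of $t$.
Since $1+tS$ is symplectic, $\Omega((1+tS)e)$ is a polynomial in $t$ of degree at most $n$ with no real zero.
Its argument therefore varies by at most $n\pi$ along $\R$.
The path defining $\psi_t(e)$ is homotopic to the path which applies first $1+tS$ and then $\exp(t\xi)$.
Hence $\psi_t(e)=2\pi t\,\nu(\xi)+O(1)$, uniformly in $x$ and $e$.
\end{proof}

\subsection{Kulikov degenerations}

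By a Kulikov degeneration we mean a proper holomorphic map $f:\mathcal X\to\D$ from a K\"ahler manifold with trivial canonical bundle, which is smooth with connected fibers over $\D\setminus\{0\}$, and whose central fiber $\bigcup D_i$ is a reduced simple normal crossing divisor.
We take the K\"ahler form so that the $D_i$ meet orthogonally.
This can be arranged within the K\"ahler class \cite[Section 7]{Rua}.

\begin{Prop}\label{prop:Kulikov}
The central fiber has arbitrarily small compact neighborhoods, each of which is the part $\{r\le0\}$ of a positive Landau--Ginzburg model.
Its fiber is a smooth fiber of $f$, and its monodromy is that of $f$ up to Hamiltonian isotopy.
\end{Prop}

We call any model constructed in the proof a Landau--Ginzburg model of $f$.

\begin{proof}
By \cite[Lemma 5.14]{McL} and \cite[Proposition 2.7]{BSV}, there are Poisson commuting functions $r_i\ge0$, defined near $D_i$ and vanishing exactly on $D_i$.
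Their Hamiltonian vector fields $\xi_i$ generate $\R/\Z$-actions which fix $D_i$ and rotate its normal line once.
Put $\alpha_0=\arg(f)/2\pi$.

We claim that $d\alpha_0(\xi_i)>0$ near $D_i$, away from the central fiber.
Write locally $f=\prod z_j$ with $D_j=\{z_j=0\}$.
For $j\ne i$ the function $\xi_i(z_j)$ vanishes on $D_i\cup D_j$.
It is thus $O(|z_i||z_j|)$, and $\xi_i(\arg z_j)=O(|z_i|)$.
On the other hand $\xi_i(\arg z_i)$ is bounded below by a positive constant near $D_i$, because $\xi_i$ rotates the normal line positively.
This proves the claim.

Next we make $\alpha_0$ equivariant.
For each $i$ in turn, replace the current function $\alpha$ by
$$\alpha(x)+\chi(r_i)\int_0^1\big(\alpha(e^{t\xi_i}x)-\alpha(x)-t\big)\,dt.$$
Here $\chi$ is a cutoff function equal to $1$ on $[0,\delta]$, and the integrand is lifted to $\R$ so as to vanish at $t=0$.
Since the actions commute, no step spoils the earlier ones.
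We obtain a circle-valued function $\alpha$, differing from $\alpha_0$ by a real function, with $d\alpha(\xi_i)=1$ on $\{r_i<\delta\}$ for all $i$.

Let $\epsilon\ll\delta$.
Choose a smooth function $\kappa$ with $\kappa=0$ on $[2\epsilon,\infty)$, $\kappa'<0$ on $(-\infty,2\epsilon)$, and $\kappa(\epsilon)=1$.
Define $r$ near the central fiber by
$$\sum_i\kappa(r_i-r)=1,$$
where a term is zero if $r_i$ is undefined.
Then $\min r_i-2\epsilon<r\le\min r_i-\epsilon$.
The Hamiltonian vector field of $r$ is $\xi=\sum c_i\xi_i$, where $c_i=\partial r/\partial r_i\ge0$, $\sum c_i=1$, and $c_i=0$ unless $r_i<r+2\epsilon$.
Near $S=\{r=0\}$ we therefore have $d\alpha(\xi)=1$.
The commuting flows of $r$ and $\alpha$ put a neighborhood of $S$ in the form \eqref{eq:end}, and we extend it to all $r\geq0$.
The resulting model is positive by Lemma \ref{lem:torus}, since $\nu(\xi_i)=1$.

It remains to identify the fiber.
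The characteristics of a level set of $\alpha_0$ are the horizontal lifts of a ray in $\D$.
The inequality $d\alpha_0(\xi)>0$ says that $r$ increases along them, so each crosses $S$ exactly once.
This identifies a fiber of $\alpha_0|_S$ symplectically with a fiber of $f$.
It also identifies the return map of $\xi$ with the monodromy of $f$, up to Hamiltonian isotopy.
Every convex combination of $\alpha_0$ and $\alpha$ increases along $\xi$.
Sliding along $\xi$ therefore identifies the fibers and return maps of $\alpha_0|_S$ and $\alpha|_S$.
\end{proof}

\section{Generation of Fukaya--Seidel categories}\label{sec:gen}

\subsection{The category}

Let $\Lambda$ be the field of series $\sum c_iq^{\lambda_i}$ with $c_i\in\C$ and real $\lambda_i\to\infty$.
It is algebraically closed.
Fix a rotation-invariant complex structure on the base $[0,\infty)\times\R/\Z$, compatible with $dr\wedge d\alpha$.
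A compatible almost complex structure on $X$ is \emph{split} on $\{r\ge r_0\}$ if it is there the sum of this structure and a family of structures on the fibers.
The ray $\alpha=0$ is called the \emph{stop}.

\begin{Def}[Branes]\label{def:brane}
A brane in $X$ is a properly embedded, graded, spin Lagrangian $K$ with a compatible almost complex structure $J_K$, such that the following hold for some $r_0$.
\begin{enumerate}
\item $K\cap\{r\ge r_0\}$ is a finite, possibly empty, union of ends $[r_0,\infty)\times\{a\}\times\ell$ with distinct angles $a\in(0,1)$.
\item $J_K$ is split on $\{r\ge r_0\}$, and its fiber part is constant along each end.
\item No non-constant $J_K$-holomorphic disc has boundary on $K$, and no non-constant $J_K$-holomorphic sphere meets $K$.
\end{enumerate}
A brane in $M$ is a closed, graded, spin Lagrangian $\ell$ with a structure $J_\ell$ satisfying (3).
An isotopy of branes is a family of branes whose Lagrangians move by a Hamiltonian isotopy.
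\end{Def}

The fiber $\ell$ of an end is a brane in $M$.
Branes carry no local systems.
Sections \ref{sec:gen} and \ref{sec:cup} apply unchanged to branes with unitary local systems of rank one, and we use this only for auxiliary tori in Section \ref{sec:A}.

All control on holomorphic curves will come from the following lemma.

\begin{Lem}\label{lem:degree}
Let $u$ be a holomorphic disc or polygon for structures which are split on $\{r\ge r_0\}$.
Suppose that its boundary conditions lie there over curves in the base.
\begin{enumerate}
\item On each component of the complement of these curves in $\{r>r_0\}$, the map $\pi\circ u$ has a constant degree. The degree is non-negative, and it is zero on unbounded components.
\item The jump of the degree across a curve is the algebraic number of times that the boundary of $u$ runs along it.
\item Unless $u$ lies in a fiber, every point of the image of $\pi\circ u$ in $\{r>r_0\}$ is in the closure of a component of positive degree.
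\end{enumerate}
\end{Lem}

\begin{proof}
The map $\pi\circ u$ is holomorphic and bounded on $u^{-1}\{r>r_0\}$, which gives (1) and (2).
If it is constant on a component of this set, then that component is open and closed in the domain, and $u$ lies in a fiber.
Otherwise it is an open map in the interior, which gives (3).
\end{proof}

We define $\cF(X)$ by localization, following Abouzaid--Seidel; see \cite[Section 3]{AA} and \cite[Section 5]{Sei-VI}.
The fibers are compact, so there is no fiberwise wrapping.
Attach to each brane a closed interval in $(0,1)$ containing its angles, and write $K>K'$ if the interval of $K$ lies above that of $K'$.
A \emph{push-off} of $K$ is obtained by bending its ends counterclockwise towards the stop and perturbing slightly.
A sequence of push-offs is \emph{cofinal} if its intervals increase to $1$.
All of the bending can be done in one compact set.

Take a countable set of branes with cofinal sequences of push-offs, such that ordered tuples are in general position.
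The directed category $\sA$ has $\hom(K,K')=CF^*(K,K')$ for $K>K'$, and otherwise only multiples of the identities.
Its operations count polygons with boundary on $K_0>\cdots>K_k$, in counterclockwise order, with weight $q^{\omega(u)}$.
The almost complex structure depends on the domain, is split near infinity, and equals $J_{K_i}$ along the side $K_i$.
Lemma \ref{lem:degree} confines the polygons to a compact set, and condition (3) of Definition \ref{def:brane} excludes bubbling at the boundary.
Since $c_1=0$, interior sphere bubbles occur in codimension two \cite{HS}.
The category $\cF(X)$ is the localization of $\sA$ at the continuation classes between push-offs.

We use the following standard properties of this construction.
\begin{itemize}
\item[(F1)] For $K>K'$ we have $H^*\hom_{\cF(X)}(K,K')=HF^*(K,K')$, compatibly with the triangle product. The category does not depend on the regular choices made, and enlarging the set of branes gives a fully faithful functor.
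\item[(F2)] Isotopic branes are isomorphic.
\item[(F3)] Let $\sA'\subset\sA$ consist of cofinal sequences of push-offs of finitely many branes. The full subcategory of $\cF(X)$ on these branes is a localization of $\sA'$. Hence the Yoneda functor embeds it fully faithfully into $\sA'$-modules. A representative $K$ which lies below all objects of $\sA'$ is sent to the Floer module $CF^*(-,K)$.
\end{itemize}
Property (F2) reduces to the usual invariance of Floer theory.
Moving an end without crossing other ends amounts to a compactly supported isotopy, followed by a change near infinity which no polygon reaches.
By (F1) we may always enlarge the set of branes to contain those under discussion.
We write $HF^*$ for the cohomology of the morphism spaces of $\cF(X)$.

The Fukaya category $\cF(M)$ is obtained in the same way.
Take a sequence of branes $\ell^{(1)},\ell^{(2)},\ldots$ in general position, in which each brane occurs infinitely often up to a small Hamiltonian isotopy.
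Morphisms go from higher to lower index, and one inverts the continuation classes.

\begin{Rem}[Regularity]\label{rem:reg}
We shall need regular structures which are split on a prescribed set $\{r\ge r_0\}$.
A polygon which meets $\{r<r_0\}$ is made regular by a perturbation there.
A polygon inside $\{r\ge r_0\}$ lifts to a pair $(v,u_M)$ of maps to the base and to $M$, and its linearized operator is triangular.
The base part is surjective if $v$ is non-constant, by automatic regularity \cite[Section 13a]{Sei-Book}.
It is also surjective if $v$ is constant and has index zero, as for a constant strip.
If $u_M$ is non-constant, a generic choice of the fiber structures then gives regularity.
A sphere either meets $\{r<r_0\}$ or lies in a fiber, so the same perturbations keep sphere bubbling in codimension two.
\end{Rem}

\begin{Def}[U-shaped branes]
A U-arc is an embedded arc $\gamma\subset(0,\infty)\times\R$ along which $\alpha$ is non-decreasing, which comes in along a ray $\alpha=a-1$ and leaves along a ray $\alpha=b$, where $0<b<a<1$.
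For a brane $\ell$ in $M$, let $\U\ell$ be the image of $\gamma\times\ell$ in \eqref{eq:end}.
We equip it with a structure which is split on $\{r\ge0\}$ and has fiber part $J_\ell$ over $\gamma$.
\end{Def}

Every component of the complement of $\gamma$ is unbounded.
By Lemma \ref{lem:degree}, discs on $\U\ell$ lie in fibers, and so do spheres which meet it.
Hence $\U\ell$ is a brane.
By (F2) its isomorphism class does not depend on $\gamma$.

\subsection{Crossing the stop}

If $K$ is a brane, then so is $\rho^tK$, except at a discrete set of times when one end lies on the stop.

\begin{Prop}\label{prop:triangle}
Suppose that an end of $\rho^{t_0}K$, with fiber $\ell$, lies on the stop.
Put $K^\pm=\rho^{t_0\pm\epsilon}K$ for small $\epsilon>0$.
Then, for a suitable grading of $\U\ell$, there is an exact triangle
$$\U\ell\longrightarrow K^+\longrightarrow K^-\longrightarrow\U\ell[1].$$
\end{Prop}

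\begin{proof}
Let $\sA'$ consist of cofinal sequences of push-offs of $K^+$, $K^-$ and $\U\ell$, with all angles in $(1-\epsilon,1)$.
We call them test branes, and regard their ends as rays in the sector $-\epsilon<\alpha<0$.
Choose $r_0$ so that, on a neighborhood of $\{r\geq r_0\}$, the test branes and $K^\pm$ consist of their ends and have split structures.

Fix $R>r_0$.
Let $K^\flat$ be obtained from $K^-$ by bending the end at $\alpha=-\epsilon$.
The new end follows that ray up to $r=R$, crosses the sector along $r=R$, and leaves along $\alpha=\epsilon$.
We use $J_\ell$ in the fibers over it.
Corners are always understood to be rounded.
Bending the same end of $\rho^tK$ to the angle $\epsilon$, for $t_0-\epsilon\le t\le t_0+\epsilon$, gives an isotopy of branes from $K^\flat$ to $K^+$; by Lemma \ref{lem:degree} the bending creates no discs.
Represent $\U\ell$ by the brane $U$ which comes in along $\alpha=-\epsilon$ as far as $r=R$ and then agrees with $K^\flat$.
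Give it the grading and spin structure of $K^\flat$ on the common part.

The branes $K^-$, $K^\flat$ and $U$ lie below all test branes.
We define their Floer modules over $\sA'$ with the same almost complex structures, split on $\{r\ge r_0\}$.
Two test branes meet only in $\{r<r_0\}$.
A polygon inside $\{r\ge r_0\}$ is therefore a strip with both corners over one point.
All its degrees vanish, so it lies in a fiber, and Remark \ref{rem:reg} applies.

For a test brane $Q$ we have, as graded vector spaces,
$$CF^*(Q,K^\flat)=CF^*(Q,U)\oplus CF^*(Q,K^-).$$
Call the generators of the first summand outer, and those of the second inner.
The outer generators lie on $r=R$ and the inner ones in $\{r<r_0\}$.

Consider a polygon $u$ with boundary on $Q_0>\cdots>Q_k>K^\flat$ which is not contained in a fiber.
Its side on $K^\flat$ runs from an input to the output.
Let $\Sigma$ be the region in $\{r_0<r<R\}$ between the segment $\sigma=(r_0,R)\times\{-\epsilon\}$ and the nearest ray of the $Q_i$.
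The region on the other side of $\sigma$ is unbounded.
So the degree of $u$ on $\Sigma$ is the algebraic number of times that its boundary runs outwards along $\sigma$.

If the input is outer and the output is inner, this degree is $-1$, which is impossible.
Thus the outer generators span a submodule.
If the input and output are of the same kind, the degree is zero.
By Lemma \ref{lem:degree}(3) the boundary of $u$ then avoids $\sigma$.
There are two cases.
\begin{itemize}
\item Both are outer. The side on $K^\flat$ stays on $r=R$, between the first and last rays of the $Q_i$. By the same lemma this is also true of every polygon with boundary on $U$. So the submodule is $CF^*(-,U)$.
\item Both are inner. The side on $K^\flat$ does not pass beyond $r=r_0$ on the bent end, so all degrees vanish and $u$ lies in $\{r\le r_0\}$. This is also true of every polygon with boundary on $K^-$. So the quotient module is $CF^*(-,K^-)$.
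\end{itemize}
We obtain a short exact sequence of $\sA'$-modules
$$0\longrightarrow CF^*(-,U)\longrightarrow CF^*(-,K^\flat)\longrightarrow CF^*(-,K^-)\longrightarrow0.$$
The assertion follows from (F2) and (F3).
\end{proof}

\subsection{The generation theorem}

\begin{Thm}\label{thm:gen}
If $X$ is positive, then the branes $\U\ell$ split-generate $\cF(X)$.
\end{Thm}

\begin{proof}
Let $K$ be a brane and $N$ a positive integer.
For $0\le t\le N$, the ends of $\rho^tK$ cross the stop finitely many times.
By (F2), Proposition \ref{prop:triangle} and the octahedral axiom, there is a morphism
$$c_N\in HF^0(\rho^NK,K)$$
whose cone is an iterated cone of shifts of U-shaped branes.
It suffices to show that $c_N=0$ for large $N$, for then $K$ is a direct summand of this cone.

Fix a push-off $K'>K$.
The brane $\rho^NK'$ is isotopic to $\rho^NK$ and has the same angles as $K'$.
Hence $HF^*(\rho^NK,K)$ is computed from the intersections of $K$ with a small compactly supported perturbation of $\rho^NK'$.
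Since $\rho^N$ preserves $r$, these intersections and their preimages under $\rho^N$ lie in a compact set independent of $N$.
The real-valued phase functions of $K$ and $K'$ are bounded on this set.
By positivity, the phase of $\rho^NK'$ at the intersections tends to infinity uniformly.
The degree of a transverse intersection differs by at most $n$ from the difference of the two phases divided by $\pi$.
So for large $N$ there is no generator of degree zero, and $c_N=0$.
\end{proof}

\section{From the fiber to the total space}\label{sec:fiber}

\subsection{The cup functor}\label{sec:cup}

\begin{Prop}\label{prop:cup}
The assignment $\ell\mapsto\U\ell$ extends to an $A_\infty$ functor $\U:\cF(M)\to\cF(X)$.
There is a grading of $\mu$ with the following property.
For every brane $\ell$ there is a class $s_\ell\in HF^0(\mu^{-1}\ell,\ell)$ such that, for all branes $\ell'$, there is a long exact sequence
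\begin{equation}\label{eq:LES}
\cdots\to HF^*(\ell',\mu^{-1}\ell)\xrightarrow{\,s_\ell\circ\,}HF^*(\ell',\ell)\xrightarrow{\ \U\ }HF^*(\U\ell',\U\ell)\to\cdots.
\end{equation}
\end{Prop}

\begin{proof}
Choose $0<b_0<a_0<b_1<a_1<\cdots$ tending to $1$, and $0<\lambda_0<\lambda_1<\cdots<1$.
Let $\gamma_i$ be the U-arc which comes in along $\alpha=a_i-1$, follows the line $r=2-\lambda_i\alpha$, and leaves along $\alpha=b_i$.
For $j>i$, the images of $\gamma_j$ and $\gamma_i$ in the base meet in exactly two points.
One is $p=(2,0)$.
The other is the point $p_{ji}$ where the outgoing ray of $\gamma_j$ crosses $\gamma_i+(0,1)$.
The two arcs bound a bigon with these corners, which encloses the circle $r=0$.

Put $U_j=\gamma_j\times\ell^{(j)}$.
For $j\geq 1$ the $\ell^{(j)}$ are the branes defining $\cF(M)$, and $\ell^{(0)}$ may be any further brane.
We assume that all of them are in general position, also after applying powers of $\mu$.
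We use structures which are split on $\{r\ge0\}$.
Each arc is embedded and contractible, so by Lemma \ref{lem:degree} the degrees of a polygon are determined by its corners.
We need the following cases, where $k>j>i$.
\begin{enumerate}
\item[(a)] All inputs and the output lie over $p$. All degrees vanish, so the polygon lies in the fiber over $p$.
\item[(b)] All inputs lie over $p$ and the output lies over some $p_{ji}$. The degree on the bigon would be $-1$, so there is no such polygon.
\item[(c)] A strip has both corners over $p_{ji}$. It lies in that fiber, where by \eqref{eq:end} its boundary conditions are $\ell^{(j)}$ and $\mu^{-1}\ell^{(i)}$.
\item[(d)] A triangle on $(U_k,U_j,U_i)$ has inputs over $p\in\gamma_k\cap\gamma_j$ and $p_{ji}$, and output over $p_{ki}$. The arcs $\gamma_k$, $\gamma_j$ and $\gamma_i+(0,1)$ bound an embedded triangle in $\{r>0\}$ with convex corners at these points. The degree is one on this triangle and zero elsewhere, so $\pi\circ u$ is its Riemann map. Thus $u$ amounts to a holomorphic triangle in $M$ on $(\ell^{(k)},\ell^{(j)},\mu^{-1}\ell^{(i)})$, for a domain-dependent structure.
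\end{enumerate}

Remark \ref{rem:reg} applies to this configuration.
Indeed, a strip either lies in a fiber or covers a bigon and meets $\{r<0\}$.
A polygon in $\{r\ge0\}$ with at least three corners has non-constant fiber component, by general position.
If its projection is constant, it is the point $p$.
There the tangent lines of the arcs, in order of decreasing index, turn clockwise through a total angle less than $\pi$.
So $p$ has degree zero for every ordered pair of arcs, and the base operator has index zero and is invertible.

It follows that the rigid polygons in (a) are exactly the rigid polygons in $M$.
By (a) and (b), the inclusion of the generators over $p$ is a strict $A_\infty$ functor $\U$ between the directed categories.
By (c) we have short exact sequences of complexes
\begin{equation}\label{eq:SES}
0\to CF^*(\ell^{(j)},\ell^{(i)})\to CF^*(U_j,U_i)\to CF^*(\ell^{(j)},\mu^{-1}\ell^{(i)})[1]\to0.
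\end{equation}
The shift in the last term does not depend on the branes, and we grade $\mu$ so that it equals $1$.
Let $c\in CF^*(\ell^{(k)},\ell^{(j)})$ be a cocycle.
Composition with $\U c$ maps \eqref{eq:SES} for $(j,i)$ to \eqref{eq:SES} for $(k,i)$.
On the first term it is composition with $c$.
By (d) the same is true on the cohomology of the last term, up to sign and a power of $q$.

Suppose that $c$ is a continuation class.
By the five lemma, composition with $\U c$ is an isomorphism $HF^*(U_j,U_0)\to HF^*(U_k,U_0)$.
Take $\ell^{(0)}$ to be a perturbation of $\ell^{(j)}$, so that $U_0\cong U_j\cong U_k$ by (F2).
The Yoneda lemma then shows that $\U c$ is an isomorphism.
Therefore $\U$ descends to the localization $\cF(M)$.

Finally fix $\ell=\ell^{(i)}$, and let $\partial_j$ be the connecting homomorphism of \eqref{eq:SES}.
We have shown that $\partial_k(x\circ c)$ equals $\partial_j(x)\circ c$, up to sign and a power of $q$.
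Take $\ell^{(j)}$ to be a perturbation of $\mu^{-1}\ell$, take $x$ to be the continuation class, and put $s_\ell=\partial_j(x)$.
For $k>j$, the map $\partial_k$ is then composition with $s_\ell$, up to a non-zero scalar in each degree.
Every $\ell'$ is isomorphic to some $\ell^{(k)}$ with $k>j$, and \eqref{eq:LES} follows.
\end{proof}

The class $s_\ell$ counts strips which cover a bigon once, that is, holomorphic sections passing through the singular fiber.

\subsection{The mirror divisor}

\begin{Thm}\label{thm:fiber}
Let $X$ be a positive Landau--Ginzburg model, let $\ell_0$ be a brane in $M$, and put $\ell_k=\mu^k\ell_0$.
Let $Y$ be a smooth connected projective variety over $\Lambda$ with an ample line bundle $\cL$.
Suppose that an equivalence $D^\pi\cF(M)\simeq D^b\mathrm{Coh}(Y)$ sends $\ell_k$ to $\cL^k$ for all $k\in\Z$, and that $s=s_{\ell_0}\in H^0(Y,\cL)$ is non-zero.
Let $Z$ be its zero scheme.
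Then there is an equivalence
$$D^\pi\cF(X)\simeq\Perf(Z)$$
which sends $\U\ell_k$ to $\cL^k|_Z$.
\end{Thm}

\begin{proof}
Write $L_k=\U\ell_k$ and $s_k=s_{\ell_k}\in H^0(Y,\cL)$.
We first show that all $s_k$ are non-zero multiples of $s$.
For $k-j$ large, \eqref{eq:LES} identifies $HF^{-1}(L_j,L_k)$ with the kernel of multiplication by $s_k$ on $H^0(Y,\cL^{k-j-1})$.
This group therefore vanishes exactly when $s_k\ne0$.
The symplectomorphism $\rho^1$ preserves $\pi$ and maps $L_k$ to $L_{k+1}$, up to a shift independent of $k$.
So the group depends only on $k-j$, and every $s_k$ is non-zero.

By exactness, $\U(s_k)=0$.
Let $m\gg k$ and $a\in H^0(Y,\cL^{m-k})$.
Then $\U(as_k)=0$, so $s_m$ divides $as_k$, again by \eqref{eq:LES}.
Since $\cL^{m-k}$ is base point free, $s_k/s_m$ is a regular function, hence a constant.

Choose $d$ such that $\cL^d$ is very ample and $H^{>0}(Y,\cL^m)=0$ for $m\ge d-1$.
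For $k-j\ge d$, the sequence \eqref{eq:LES} gives
\begin{equation}\label{eq:ring}
HF^*(L_j,L_k)=\frac{H^0(Y,\cL^{k-j})}{s\,H^0(Y,\cL^{k-j-1})}=H^*(Z,\cL^{k-j}),
\end{equation}
concentrated in degree zero.
These identifications respect composition, because $\U$ is a functor.

For every $N$, the bundles $\cL^{di}$ with $i\le N$ split-generate $D^b\mathrm{Coh}(Y)$ \cite[Theorem 4]{Orl}.
Applying $\U$, we see that the $L_{di}$ with $i\le N$ split-generate every U-shaped brane.
By Theorem \ref{thm:gen} they split-generate $\cF(X)$.
Lemma \ref{lem:alg} now gives an equivalence with $\Perf(Z)$ which sends $L_{di}$ to $\cL^{di}|_Z$.

Let $E$ be the image of an arbitrary $L_k$.
By \eqref{eq:ring}, the graded module $\bigoplus_{i\gg0}H^*(Z,E\otimes\cL^{di})$ is that of the sheaf $\cL^k|_Z$.
Serre's theorems give $E\cong\cL^k|_Z$.
\end{proof}

\section{Local Calabi--Yau manifolds of type $\widetilde A$}\label{sec:A}

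\subsection{Toric geometry}\label{sec:toric}

Let $\Gamma\subset\Z^g$ have finite index.
Let $\mathscr T$ be a $\Gamma$-periodic triangulation of $\R^g$ by unimodular lattice simplices.
Let
$$\varphi(v)=\tfrac12\langle v,Bv\rangle+\varphi_0(v),\qquad v\in\Z^g,$$
where $B$ is a positive definite real symmetric matrix and $\varphi_0$ is $\Gamma$-periodic.
We assume that the piecewise linear extension of $\varphi$ over $\mathscr T$ is strictly convex.
Up to affine functions, such $\varphi$ are exactly the data of the invariant polyhedra of \cite[Section 2.4]{KL}.
The manifolds $X_{({\bf d})}$ arise when $\Gamma=\prod d_i\Z$ and $\mathscr T$ refines the tiling by unit cubes.

Let $\widetilde X$ be the symplectic toric manifold with moment polyhedron
$$P=\{(y,\eta)\in\R^g\times\R\ |\ l_v:=\langle v,y\rangle+\eta+\varphi(v)\ge0\ \text{ for all }v\in\Z^g\}.$$
Its fan is the cone over $\mathscr T$.
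With angle coordinates $(\theta,\alpha)\in\R^{g+1}/\Z^{g+1}$, we have $\omega=dy\wedge d\theta+d\eta\wedge d\alpha$.
An element $k\in\Gamma$ acts by
$$(y,\eta,\theta,\alpha)\longmapsto\big(y+Bk,\ \eta+\langle k,y\rangle+\tfrac12\langle k,Bk\rangle,\ \theta-\alpha k,\ \alpha\big).$$
This action is free and symplectic, and pulls $l_v$ back to $l_{v+k}$.
We put $X=\widetilde X/\Gamma$.
The toric volume form $\Omega$ descends to $X$.

\begin{Prop}\label{prop:toric}
$X$ is a positive Landau--Ginzburg model with
$$M=\R^g/B\Gamma\times\R^g/\Z^g,\qquad\omega_M=dy\wedge d\vartheta,\qquad\mu(y,\vartheta)=(y,\vartheta-B^{-1}y).$$
\end{Prop}

\begin{proof}
Put $c=1-\min\varphi_0$ and $r=\eta-\frac12\langle B^{-1}y,y\rangle-c$.
This function is $\Gamma$-invariant, and
$$l_v=r+c+\varphi_0(v)+\tfrac12\big\langle v+B^{-1}y,\ B(v+B^{-1}y)\big\rangle.$$
Hence $r$ is proper and bounded below on $X$, and $l_v\ge r+1$.
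On $\{r\ge0\}$, lift $\alpha$ to $\R$ and put $\vartheta=\theta+\alpha B^{-1}y$.
Then $\vartheta$ is $\Gamma$-invariant.
Since $B$ is symmetric, $\omega=dr\wedge d\alpha+dy\wedge d\vartheta$.
This is the form \eqref{eq:end}, with the stated monodromy.

The torus of $\widetilde X$ acts on a neighborhood of each of its orbits in $X$.
The form $\Omega$ is invariant under translation in $\theta$ and has weight one under translation in $\alpha$.
So $\nu$ is the last coordinate on the Lie algebra.
Since $dr=(-B^{-1}y,1)$, Lemma \ref{lem:torus} applies.
\end{proof}

To compare with the disc counts of \cite{KL}, we need a toric complex structure which is split.
Let $\chi$ be a convex function on $[0,\infty)$ which vanishes on $[1,\infty)$ and such that $\chi(x)-\frac1{4\pi}x\log x$ is smooth.
The locally finite sum
$$G=\sum_v\chi(l_v)+e^{-r}$$
is $\Gamma$-invariant and strictly convex, and it has Guillemin's boundary behavior \cite{Gui}.
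It therefore defines a toric K\"ahler structure which descends to $X$.
On $\{r\ge0\}$ the toric function $w:X\to\D$ is
$$w=\exp2\pi(\partial_\eta G+i\alpha)=\exp2\pi(-e^{-r}+i\alpha).$$
We give the base the complex structure of $w$.
Then $\pi$ is identified with $w$, and the toric complex structure is split on $\{r\ge0\}$.

\subsection{The mirror hypersurface}

We recall from \cite[Section 3]{KL} that the non-zero open Gromov--Witten invariants $n_\beta$ of a regular moment map fiber occur in classes $\beta_v+C$.
Here $\beta_v$ has area $l_v$ and boundary $(v,1)$, and $C$ is an effective curve class.
Moreover $n_{\beta_v}=1$, and the invariants are preserved by $\Gamma$.
Thus the series $\Delta_v$ in \eqref{eq:Fopen} has leading term $1$ and is $\Gamma$-periodic in $v$.
It lies in $\Lambda$ by Gromov compactness.
Up to a scalar and a rescaling of the variables, \eqref{eq:Fopen} is the potential of \cite[Theorem 3.1]{KL}.

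For $k\in\Gamma$ we have
$$F^\open(q^{Bk}z)=q^{-\frac12\langle k,Bk\rangle}z^{-k}F^\open(z).$$
Since $B$ is positive definite, this factor of automorphy defines an ample line bundle on $A=(\Lambda^\times)^g/q^{B\Gamma}$, and $A$ is an abelian variety \cite{FvdP}.
The sections of this bundle are the series $\sum c_vq^{\varphi(v)}z^v$ with $c_v$ periodic.
By Riemann--Roch, the divisor $H=\{F^\open=0\}$ satisfies
\begin{equation}\label{eq:RR}
H^g/g!=[\Z^g:\Gamma].
\end{equation}

\begin{Lem}\label{lem:smooth}
The divisor $H$ is smooth, and in particular reduced.
\end{Lem}

\begin{proof}
Let $z\in(\Lambda^\times)^g$ have valuation $y$.
We have
$$(z_1\partial_1F^\open,\ldots,z_g\partial_gF^\open,F^\open)=\sum_v\Delta_v\,q^{\varphi(v)}z^v\cdot(v,1).$$
The valuation $\varphi(v)+\langle v,y\rangle$ of the coefficient is minimal exactly on the vertices of a simplex of $\mathscr T$.
The corresponding vectors $(v,1)$ are linearly independent, so the sum is non-zero.
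\end{proof}

A point $z\in A$ determines a torus $T_z=\{y\}\times\R^g/\Z^g\subset M$ with a unitary local system, by the rule $z^v=q^{\langle v,y\rangle}\Hol(v)$.
We give it the translation-invariant spin structure.
The following is a special case of Abouzaid's theorem on family Floer cohomology.

\begin{Thm}[{Abouzaid \cite[Corollary 1.2]{Abo}}]\label{thm:Abouzaid}
There is a fully faithful $A_\infty$ functor $\cE:\cF(M)\to D^b\mathrm{Coh}(A)$.
The cohomology of the derived fiber of $\cE(\ell)$ at $z$ is $HF^*(T_z,\ell)$, up to a fixed shift, naturally in $\ell$.
\end{Thm}

The second sentence is the definition of the functor, which we have dualized to make it covariant.
The theorem applies because the base of the Lagrangian fibration $M\to\R^g/B\Gamma$ has $\pi_2=0$, and the grading induced by $\Omega$ is the one given by this fibration.
The gerbe of \cite{Abo} is trivial, since the fibration has a Lagrangian section and the base is parallelizable.
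We use rigid analytic GAGA to pass to algebraic sheaves.

\subsection{Sections and discs}

Let $\ell_0=\{\vartheta=0\}$, so that $\ell_k=\mu^k\ell_0=\{\vartheta=-kB^{-1}y\}$.
Each $\ell_k$ meets each $T_z$ transversely in one point.
The torus $M$ contains no non-constant holomorphic sphere, and its linear Lagrangians bound no non-constant holomorphic disc, for any compatible structure.

\begin{Prop}\label{prop:disc}
For every $k\in\Z$ and $z\in A$, the group $HF^*(\U T_z,\U\ell_k)$ vanishes if and only if $z\notin H$.
\end{Prop}

\begin{proof}
Fix $0<b<a<b'<a'<1$.
Let $\gamma$ be the U-arc with rays $\alpha=a-1$ and $\alpha=b$, joined along $r=1$.
Let $\gamma'$ be the U-arc with rays $\alpha=a'-1$ and $\alpha=b'$, joined along $r=2$.
Put $L=\gamma\times\ell_k$ and $L'=\gamma'\times T_z$.
Since $\mu$ preserves $T_z$, we can also transport $T_z$ around the whole circle $r=2$.
The result is the image $\T\subset X$ of a moment map fiber of $\widetilde X$.
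Extend the local system to $\T$ in any way.
We use generic structures which are split on $\{r\geq0\}$, and the same ones for the pairs $(L',L)$ and $(\T,L)$.

We first count discs on $\T$.
The Maslov index of a disc is twice its degree over $\{0<r<2\}$.
A holomorphic disc of degree zero lies in a fiber and is constant.
So there is no non-constant disc of Maslov index $\le0$, and no non-constant sphere meets $\T$.
This holds for every split structure, and such structures form a connected space.
The counts of discs of Maslov index $2$ are therefore the same for all of them \cite{FOOO,Aur}.
For a generic structure these discs are regular, being simple, and for the toric structure their virtual counts are the $n_\beta$.
Since discs lift to $\widetilde X$, the weighted count is
$$m_0(\T)=\sum_v\Delta_v\,q^{l_v}\Hol(v,1)=z_0\,F^\open(z),\qquad z_0=q^\eta\,\Hol(0,1)\ne0.$$

Both $CF^*(L',L)$ and $CF^*(\T,L)$ have exactly two generators: $x$ over $(2,b)$ and $x'$ over $(2,a)$.
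The arc $\gamma$ divides $\{0<r<2\}$ into the rectangle $R=(1,2)\times(a-1,b)$ and its complement $R'$.
By Lemma \ref{lem:degree}, every non-constant strip for $(L',L)$ has input $x'$ and output $x$, and has degree one on $R'$ and zero elsewhere.
Thus $\partial x'=\delta x$ and $\partial x=0$ for some $\delta\in\Lambda$, and $HF^*(L',L)=0$ if and only if $\delta\ne0$.

Now consider $(\T,L)$.
The degrees of a strip are determined by its corners, up to adding a constant on $\{0<r<2\}$.
Adding $1$ raises the index by $2$.
A strip with degree one on $R$ and zero elsewhere projects to the Riemann map of $R$.
Its fiber component lifts to a strip between two transverse affine Lagrangian planes, so it is constant.
There is therefore exactly one such strip.
It is regular of index one, because the operator of a constant strip in $M$ is invertible.
It has input $x$ and output $x'$.
Hence $\partial x=\delta'x'$ with $\delta'\ne0$.

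The strips of index one with input $x'$ are then those with degree one on $R'$ and zero elsewhere.
By Lemma \ref{lem:degree}(3), their boundary on $\T$ stays over $\{2\}\times[b,a]$, where $\T$ and $L'$ coincide.
The same holds for the strips of $(L',L)$.
So the two moduli spaces agree, and $\partial x'=\pm\delta x$.

Since $L$ bounds no disc, the ends of the moduli space of strips of index two give Oh's identity $\partial^2=\pm m_0(\T)$ \cite{Oh,FOOO}.
We conclude that
$$\delta\delta'=\pm z_0\,F^\open(z),$$
and so $\delta\ne0$ if and only if $F^\open(z)\ne0$.
\end{proof}

\subsection{The equivalence}

\begin{Thm}\label{thm:main}
For all data $(\Gamma,\mathscr T,\varphi)$ as in Section \ref{sec:toric}, there is an equivalence
$$D^\pi\cF(X)\simeq D^b\mathrm{Coh}(H),\qquad H=\{F^\open=0\}\subset A,$$
which sends $\U\ell_k$ to $\cO_A(kH)|_H$.
\end{Thm}

\begin{proof}
The complex $\cE_k=\cE(\ell_k)$ has one-dimensional derived fibers, so it is a shift of a line bundle.
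Consider the morphism $s_{\ell_k}:\cE_{k-1}\to\cE_k$.
By \eqref{eq:LES} with $\ell'=T_z$, it is an isomorphism on the fibers at $z$ if and only if $HF^*(\U T_z,\U\ell_k)=0$.
By Proposition \ref{prop:disc}, this happens if and only if $z\notin H$.
In particular all $\cE_k$ sit in the same degree, and $s_{\ell_k}\ne0$.
Since $H$ is reduced, the divisor of $s_{\ell_k}$ is $H+E_k$ with $E_k$ effective or zero.

The Lagrangians $\ell_{k-1}$ and $\ell_k$ meet transversely in $[\Z^g:\Gamma]$ points.
Full faithfulness and \eqref{eq:RR} give
$$\frac{(H+E_k)^g}{g!}=\chi(\cE_{k-1},\cE_k)\le[\Z^g:\Gamma]=\frac{H^g}{g!}.$$
An effective divisor on an abelian variety is nef, so $(H+E_k)^g\ge H^g+gH^{g-1}E_k$.
As $H$ is ample, this forces $E_k=0$.

Put $\cL=\cO_A(H)$ and tensor the functor $\cE$ with $\cE_0^{-1}$.
It then sends $\ell_k$ to $\cL^k$.
These bundles split-generate, so we obtain an equivalence $D^\pi\cF(M)\simeq D^b\mathrm{Coh}(A)$.
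The section $s_{\ell_0}$ has zero scheme $H$, and $X$ is positive by Proposition \ref{prop:toric}.
Theorem \ref{thm:fiber} gives $D^\pi\cF(X)\simeq\Perf(H)$.
Finally $\Perf(H)=D^b\mathrm{Coh}(H)$ by Lemma \ref{lem:smooth}.
\end{proof}

\begin{Cor}
The category $D^\pi\cF(X)$ is smooth and proper.
For $g\ge2$ it determines the hypersurface $\{F^\open=0\}$ up to isomorphism, and its group of autoequivalences is $(\mathrm{Aut}(H)\ltimes\mathrm{Pic}(H))\times\Z$.
\end{Cor}

\begin{proof}
The variety $H$ is smooth and projective.
For $g\ge2$ it is connected, and its canonical bundle $\cO_A(H)|_H$ is ample.
The remaining assertions follow from the theorems of Bondal--Orlov \cite{BO}.
\end{proof}

\begin{Ex}
For the surface $\widetilde A_{d-1}$, the hypersurface $H$ consists of $d$ points.
The category is generated by $d$ mutually orthogonal exceptional objects.
For $X_{(1,\ldots,1)}$, all $\Delta_v$ equal the function $\Delta$ of \cite{KL}, and $H$ is a translate of the theta divisor.
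In particular $D^\pi\cF(X_{(1,1)})$ is the derived category of a curve of genus $2$.
For general ${\bf d}$, the equation of $H$ is the combination of Riemann theta functions with characteristics computed in \cite[Sections 5 and 6]{KL}, with the open Gromov--Witten generating functions among its coefficients.
\end{Ex}

\section{Speculation}\label{sec:spec}

Two questions remain open.
First, Theorem \ref{thm:fiber} assumes that $s\neq0$ and says nothing about the singularities of $Z$.
We expect positivity to force $s\ne0$ and $Z$ to be smooth.
The reason is that a closed-string version of the proof of Theorem \ref{thm:gen} should make $c_N$ vanish on all twisted complexes at once, and so make $\cF(X)$ homologically smooth.
Second, one would like to recover the whole conic fibration $uv=F^\open$, and not only its discriminant.
Its derived category should be the wrapped Fukaya category of the complement of a smooth fiber in $X$.

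\section{Appendix}

The following lemma is a variant of Serre's description of coherent sheaves by graded modules.
It is the reason that no higher $A_\infty$ product had to be computed.

\begin{Lem}\label{lem:alg}
Let $Z$ be a projective scheme over $\Lambda$, and let $\cO(1)$ be very ample with $H^{>0}(Z,\cO(m))=0$ for $m\ge1$.
Let $\cT$ be a split-closed pretriangulated $A_\infty$ category with objects $E_i$, $i\in\Z$, such that:
\begin{enumerate}
\item for $i<j$ there are isomorphisms $\Hom^*(E_i,E_j)\cong H^*(Z,\cO(j-i))$, compatible with composition;
\item for every $N$, the objects $E_i$ with $i\le N$ split-generate $\cT$.
\end{enumerate}
Then there is an equivalence $\cT\simeq\Perf(Z)$ which sends $E_i$ to $\cO(i)$.
\end{Lem}

\begin{proof}
Let $\cD$ be the linear category with objects $D_i$, $i\in\Z$, with $\Hom(D_i,D_j)=H^0(Z,\cO(j-i))$ for $i<j$, and otherwise only multiples of the identities.
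The directed subcategory of $\cT$ on the $E_i$ has cohomology $\cD$, concentrated in degree zero.
It is therefore quasi-isomorphic to $\cD$.
We obtain a functor $\Phi:\Tw\,\cD\to\cT$ on twisted complexes, with $\Phi(D_i)=E_i$.

Let $\cN\subset\Tw\,\cD$ consist of the objects $C$ with $\Hom^*(D_i,C)=0$ for $i\ll0$.
We show that $\Phi$ identifies $\cT$ with the split closure of $\Tw\,\cD/\cN$.
This proves the lemma, because $\Perf(Z)$ with the objects $\cO(i)$ also satisfies (1) and (2), by \cite[Theorem 4]{Orl}.

Write $\cD_N$ for the twisted complexes built from the $D_i$ with $i\le N$.
By (1), for every $C$ and all sufficiently negative $N$,
\begin{equation}\label{eq:approx}
\Hom^*(P,C)\cong\Hom^*(\Phi P,\Phi C)\qquad\text{for }P\in\cD_N.
\end{equation}
Together with (2), this gives $\Phi(\cN)=0$.

We claim that for every $C$ and $N$ there is a morphism $P\to C$ with $P\in\cD_N$ and cone in $\cN$.
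For $C=D_j$, take $m\geq\max(1,j-N)$ and $V=H^0(Z,\cO(m))$.
The Koszul complex
$$\cdots\to\textstyle\bigwedge^2V\otimes D_{j-2m}\to V\otimes D_{j-m}\to D_j$$
lies in $\cN$ by Serre vanishing, and we let $P$ be its part to the left of $D_j$.
Next suppose that the claim holds for $C_1$ and $C_2$, and let $C_1\to C_2$ be a morphism.
Choose $P_2\to C_2$ with $P_2\in\cD_N$ and cone $Q\in\cN$.
Then choose $P_1\to C_1$ with $P_1\in\cD_{N'}$, where $N'\le N$ is so negative that $\Hom^*(P_1,Q)=0$.
The composite $P_1\to C_2$ lifts to $P_2$.
Taking cones proves the claim for the cone of $C_1\to C_2$, and hence for all $C$.

Now let $C,C'$ be twisted complexes.
Choose $P\to C$ as in the claim, with $N$ so negative that \eqref{eq:approx} holds for $C'$.
Then
$$\Hom^*(\Phi C,\Phi C')\cong\Hom^*(\Phi P,\Phi C')\cong\Hom^*(P,C'),$$
so $\Phi$ is full on the quotient.
Suppose that a roof $C\leftarrow C''\to C'$ is sent to zero.
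Choose $P\to C''$ in the same way.
By \eqref{eq:approx} the composite $P\to C'$ is zero, so the roof is zero in the quotient.
Thus $\Phi$ is fully faithful on $\Tw\,\cD/\cN$, and its image split-generates $\cT$ by (2).
\end{proof}

\end{document}
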